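\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\vare}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Stable complexity and simplicial volume: an exponential gap]{An exponential gap between \\ stable complexity and simplicial volume}
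\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Francaviglia, Frigerio and Martelli proved that the ratio between the stable $\Delta$-complexity $\sigma_\infty(M)$ and the simplicial volume $\|M\|$ is bounded away from $1$ on closed hyperbolic manifolds of any fixed dimension $n\ge 4$. We show that this ratio is exponentially large: it is at least $e^{\kappa n}$ for an absolute constant $\kappa>0$, and at most $e^{n/2}$ when $n$ is large. The same bounds hold for the stable integral and the integral foliated simplicial volume.

We also settle the three-dimensional case: the equality $\sigma_\infty(M)=\|M\|$ holds for every closed aspherical $3$-manifold. A closed hyperbolic manifold therefore satisfies it if and only if its dimension is at most three.
\end{abstract}

\maketitle

\section*{Introduction}
The \emph{$\Delta$-complexity} $\sigma(M)$ of a closed $n$-manifold $M$ is the least number of $n$-simplices from which $M$ can be assembled by gluing facets in pairs. Milnor and Thurston \cite{MT} considered its stable version
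$$\sigma_\infty(M)=\inf_{\widetilde M\stackrel d\to M}\frac{\sigma(\widetilde M)}d,$$
where $\widetilde M$ ranges over the finite coverings of $M$ and $d$ is the degree. Both $\sigma_\infty(M)$ and Gromov's simplicial volume $\|M\|$ are multiplicative under finite coverings, and $\|M\|\le\sigma_\infty(M)$. This paper is about the following problem.

\begin{quest}
How large is $\sigma_\infty(M)/\|M\|$ when $M$ is hyperbolic?
\end{quest}

The ratio is $1$ for surfaces. The main theorem of Francaviglia, Frigerio and Martelli \cite{FFM} gives, for each $n\ge4$, a constant $C_n<1$ with $\|M\|\le C_n\sigma_\infty(M)$. Frigerio, L\"oh, Pagliantini and Sauer \cite{FLPS} extended this to the integral foliated simplicial volume. Both proofs exploit the failure of regular ideal simplices to close up around a face of codimension two. That defect fades as $n$ grows, and the constants of \cite{FFM} tend to $1$. We prove that the optimal constants tend to $0$ exponentially fast.

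\begin{teo}\label{main:teo}
There is an absolute constant $\kappa>0$ such that
$$\sigma_\infty(M)\ge e^{\kappa n}\,\|M\|$$
for every closed hyperbolic manifold $M$ of dimension $n\ge4$.
\end{teo}

The proof applies to the stable integral and the integral foliated simplicial volume as well (Theorem \ref{foliated:teo}), and for large $n$ to cycles with arbitrary coefficients (Corollary \ref{cycles:cor}).

No bound can grow faster than exponentially. Let $v_n$ denote the volume of the regular ideal simplex in $\matH^n$. The following is a quantitative form of the converse inequality of \cite{FFM}, whose proof is credited there to Souto.

\begin{prop}\label{converse:prop}
Every closed hyperbolic $n$-manifold $M$ satisfies $\sigma_\infty(M)\le D_n\|M\|$, where
$$D_n=v_n\,\frac{(n-1)^n}{n+1}\sqrt{\frac{(n+1)!}{n^n}}\ \sim\ \frac{e^{n/2}}{(2\pi n)^{1/4}}.$$
\end{prop}

So the logarithm of $\sigma_\infty(M)/\|M\|$ has order exactly $n$, uniformly in $M$. We do not determine the best exponent, and our $\kappa$ is very small; see Question \ref{exponent:quest}.

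In dimension three it is shown in \cite{FFM} that the ratio can be arbitrarily close to $1$, and it is asked whether it always equals $1$. The analogous question with integral singular cycles in place of triangulations was answered positively in \cite{FLPS}, building on work of L\"oh and Pagliantini \cite{LP}. Fauser, L\"oh, Moraschini and Quintanilha \cite{FLMQ} then extended that answer to all aspherical $3$-manifolds. An integral cycle need not come from a triangulation, and to our knowledge the original question has remained open. We answer it by combining the ergodic input of those papers with a geometric patching argument.

\begin{teo}\label{three:teo}
Every closed aspherical $3$-manifold $M$ satisfies $\sigma_\infty(M)=\|M\|$.
\end{teo}

\begin{cor}
A closed hyperbolic $n$-manifold $M$ satisfies $\sigma_\infty(M)=\|M\|$ if and only if $n\le3$.
\end{cor}

\subsection{Structure of the paper}
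Section \ref{prel:sec} collects some tools and contains the proof of Proposition \ref{converse:prop}. Theorem \ref{main:teo} is proved in Section \ref{higher:sec} and Theorem \ref{three:teo} in Section \ref{three:sec}; these two sections are independent. Section \ref{final:sec} treats the integral versions of the simplicial volume and states what remains open.

\section{Preliminaries}\label{prel:sec}
Throughout the paper $N=n+1$ and logarithms are natural. Asymptotic notation and the phrase ``for large $n$'' are always uniform in all the other data.

\subsection{Hyperbolic manifolds}
By a theorem of Gromov and Thurston \cite{Gro,Thu}, a complete hyperbolic $n$-manifold of finite volume satisfies $\|M\|=\vol(M)/v_n$. In the cusped case, invariants of $M$ are understood to be those of its compact core. We use Milnor's estimate $v_n\sim e\sqrt n/n!$, see \cite{HM}.

The \emph{Klein chart} at $a\in\matH^n$ is the map $u^a\colon\matH^n\to T_a\matH^n\cong\R^n$ sending $x$ to the vector of length $\tanh d(a,x)$ that points towards $x$. It takes geodesic simplices to Euclidean simplices in the unit ball, and it does not increase volumes. We write $V(r)$ for the volume of a ball of radius $r$ in $\matH^n$.

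\subsection{Euclidean simplices}
For a matrix $A$, let $\|A\|_1$ be the sum of its singular values and $\|A\|_2$ its Hilbert--Schmidt norm. If $A$ has $N$ columns $a_v\in\R^n$, let $J(A)$ be the absolute value of the determinant of the vectors $(a_v,1)\in\R^N$. This is $n!$ times the volume of the simplex with vertices $a_v$. We have
\begin{equation}\label{det:eq}
J(A)\le\sqrt N\left(\frac{\|A\|_1+1}N\right)^N,\qquad \|A\|_1\le\sqrt N\,\|A\|_2.
\end{equation}
For the first inequality, append to $A$ the unit row $N^{-1/2}(1,\dots,1)$ and compare the geometric and arithmetic means of the singular values.

The next lemma is due to Maurey \cite{Pis}.

\begin{lemma}\label{maurey:lemma}
The convex hull of at most $N$ points of the unit ball is covered by $\binom{N+k-1}k$ balls of radius $k^{-1/2}$. This number is at most $N^k$, and at most $4^N$ if $k=N$.
\end{lemma}
\begin{proof}
Any point of the hull is the expectation of a random vertex. The average of $k$ independent copies of this vertex is at mean square distance at most $1/k$ from it. There are at most $\binom{N+k-1}k$ such averages.
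\end{proof}

\subsection{Entropy}
We denote Shannon entropy by $H$ and mutual information by $I$, and we use their basic properties \cite{CT}. Let $\sfP,\sfQ$ be probability measures on a finite set. The inequality $\log x\ge2(1-x^{-1/2})$ shows that the relative entropy $\mathrm{KL}(\sfP\|\sfQ)=\sum\sfP\log(\sfP/\sfQ)$ is at least $\sum(\sqrt\sfP-\sqrt\sfQ)^2$. By Cauchy--Schwarz, every real function $T$ therefore satisfies
\begin{equation}\label{hellinger:eq}
|\E_\sfP T-\E_\sfQ T|\le\sqrt{\mathrm{KL}(\sfP\|\sfQ)}\,\Big(\sqrt{\E_\sfP T^2}+\sqrt{\E_\sfQ T^2}\Big).
\end{equation}

\subsection{Converse inequality}
We use Poisson--Delaunay triangulations of low intensity. Their density is known \cite{DCELU,DT}, and we recall the short computation.

\begin{proof}[Proof of Proposition \ref{converse:prop}]
In a finitely generated linear group, the ball of radius $k$ injects into a finite quotient of order $e^{O(k)}$ \cite{BC}. Hence there is $C=C(M)$ such that, for all large $\rho$, some finite covering $M_\rho$ of $M$ has injectivity radius greater than $4\rho$ and volume at most $e^{C\rho}$.

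Fix $\lambda>0$ and let $S\subset M_\rho$ be a Poisson process of intensity $\lambda$. We can cover $M_\rho$ by at most $e^{C\rho}$ balls of radius $\rho/2$, and each of them misses $S$ with probability $e^{-\lambda V(\rho/2)}$. So $S$ is $\rho$-dense with probability tending to $1$ as $\rho\to\infty$. In that case its Delaunay decomposition is almost surely a triangulation of $M_\rho$. Its $n$-simplices correspond to the $N$-element subsets of $S$ that lie on the boundary of an empty ball of radius at most $\rho$.

Parametrize $N$ points on a sphere as $\exp_x(r\theta_i)$, with $\theta_i$ unit vectors. Varying $\theta_i$ moves the $i$-th point tangentially, and its radial displacement is $\langle\theta_i,dx\rangle+dr$. The Jacobian is thus $(\sinh r)^{(n-1)N}J(\theta_0,\dots,\theta_n)$. By the Mecke formula, the expected number of the subsets above is at most $\vol(M_\rho)$ times
$$\frac{\lambda^N\,\E J}{N!}\int_0^\infty V'(r)^Ne^{-\lambda V(r)}\,dr,$$
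where $\E J$ is the mean of $J$ over independent uniform unit vectors. Since $V'/V\to n-1$ at infinity, the substitution $w=\lambda V(r)$ shows that this quantity tends to $(n-1)^n\,\E J/N$ as $\lambda\to0$. Therefore $\sigma_\infty(M)\le\vol(M)(n-1)^n\,\E J/N$. Finally
$$(\E J)^2\le\E J^2=N!\,\det\E\big[(\theta,1)(\theta,1)^T\big]=N!/n^n.\qedhere$$
\end{proof}

\section{Higher dimensions}\label{higher:sec}
In this section a \emph{simplex} in $\matH^n$ is a set $\Delta$ of $N$ points, and $[\Delta]$ is its convex hull, which may be degenerate. Let $\calZ$ be a family of simplices whose hulls are locally finite. A simplicial cycle supported on $\calZ$, with coefficients in any abelian group, has a \emph{degree}: it is the signed sum of the coefficients of the simplices that cover a generic point. We call $\calZ$ \emph{essential} if it supports a cycle of nonzero degree. Our goal is the following.

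\begin{teo}\label{weights:teo}
There is $\kappa>0$ such that, for large $n$, one can assign to every simplex $\Delta$ a measurable function $\omega_\Delta\colon\matH^n\to[0,\infty)$, equivariantly under isometries, so that
$$\int_{\matH^n}\omega_\Delta\le\frac{e^{-\kappa n}}{n!}$$
and $\sum_{\Delta\in\calZ}\omega_\Delta\ge1$ everywhere, for every essential family $\calZ$.
\end{teo}

\begin{cor}\label{cycles:cor}
Let $n$ be large and $M$ be a closed orientable hyperbolic $n$-manifold. Every triangulation of $M$ has at least $e^{\kappa n}\|M\|$ simplices. So does every singular cycle representing a nonzero class in $H_n(M;A)$, for any abelian group $A$.
\end{cor}
\begin{proof}
Let $k$ be the number of simplices. Lift them to $\matH^n$ in all possible ways and take their vertex sets, discarding those with fewer than $N$ points. Straightening is a bounded homotopy and preserves the degree, so we obtain an essential family made of at most $k$ orbits of $\pi_1(M)$. Integrating $\sum\omega_\Delta\ge1$ over a fundamental domain gives $\vol(M)\le ke^{-\kappa n}/n!\le ke^{-\kappa n}v_n$.
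\end{proof}

Applied to the finite coverings of the orientation covering of $M$, the corollary proves Theorem \ref{main:teo} for large $n$. The finitely many remaining dimensions $n\ge4$ are covered by the main theorem of \cite{FFM}, after decreasing $\kappa$.

\subsection{Strategy of the proof of Theorem \ref{weights:teo}}
Seen from its centre, a simplex of nearly maximal volume looks like an orthonormal frame. Take a random simplex of this kind in a complex and reveal $j$ of its vertices, where $j/N$ is small. Their average locates the centre with an error of about $j^{-1/2}$.

Ignore factors of the form $e^{O(N)}$. A volume count shows that at most $(N/j)^{N/2}$ simplices contain the revealed vertices, unless they overlap so much as to be negligible. On the other hand, orthogonality forces at least $(N/j)^{3N/4}$ such simplices if the average remains the best estimate of the centre as more vertices are revealed. Hence a better estimate exists. Pushing points towards it shrinks all these simplices at once, by a definite factor in most directions, and therefore by an exponential factor in volume.

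We carry this out in Euclidean space and return to $\matH^n$ at the end. Fix the constants
$$s=e^{-70},\qquad\vare=\frac{s^{3/2}}{15000},\qquad\eta=\frac\vare{256},$$
and assume for the rest of the section that $n$ is large.

\subsection{The entropy of a random frame}\label{entropy:sub}
Let $\calV$ be a finite set, with a vector $u_v\in\R^n\subset\R^N$ of norm at most $1$ for each $v\in\calV$.

\begin{defn}
A subset $\tau\subset\calV$ is \emph{nearly orthonormal} if there is an orthonormal family $(e_v)_{v\in\tau}$ in $\R^N$ with $\sum_{v\in\tau}|u_v-e_v|^2\le\eta^2N$.
\end{defn}

This property passes to subsets. If $|\tau|=N$ and $U$ is the square matrix with columns $u_v$, $v\in\tau$, then the squared distance from $U$ to the orthogonal group is $\|U\|_2^2+N-2\|U\|_1$. Thus
\begin{equation}\label{irregular:eq}
\|U\|_1\le(1-\eta^2/2)N\quad\text{if $\tau$ is not nearly orthonormal.}
\end{equation}

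Let $(Z,\tau)$ be a random pair of subsets of $\calV$, where $\tau$ is always nearly orthonormal and has cardinality $m\ge0.9N$. Given $(Z,\tau)$, list $\tau$ in uniformly random order as $X_1,\dots,X_m$, and set
$$F_j=\{X_1,\dots,X_j\},\qquad\calF_j=(Z,X_1,\dots,X_j),$$
$$b_j=\frac1{m-j}\sum_{v\in\tau\setminus F_j}u_v,\qquad\zeta_j=\frac1j\sum_{v\in F_j}u_v-b_j.$$
Put $j_0=\lceil sN\rceil$ and $j_1=\lfloor N/1000\rfloor$.

\begin{prop}\label{entropy:prop}
Suppose that $H(\tau\mid\calF_{j_0})\le\frac N2\log\frac N{j_0}+10N$. Then for some $j\in[j_0,j_1]$ we have
\begin{equation}\label{bias:eq}
\E\big|\E[\zeta_j\mid\calF_j]\big|^2\ge\frac1{100j}.
\end{equation}
\end{prop}

The main step concerns the quantity $I_j=I(X_{j+1};X_{j+2}\mid\calF_j)$.

\begin{lemma}\label{pair:lemma}
If $j\in[j_0,j_1]$ and \eqref{bias:eq} fails, then $I_j\ge 3N/(4j^2)$.
\end{lemma}
\begin{proof}
Write $X=X_{j+1}$, $Y=X_{j+2}$ and $k=m-j\ge0.899N$. Let $\sfP$ be the law of $(\calF_j,X,Y)$. Let $\sfQ$ be the law obtained by making $X$ and $Y$ conditionally independent given $\calF_j$, with unchanged conditional marginals. Then $I_j=\mathrm{KL}(\sfP\|\sfQ)$. We apply \eqref{hellinger:eq} to
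$$T=\langle u_X,Au_Y\rangle,\qquad A=\Big(\mathrm{Id}+\frac1{100}\sum_{v\in F_j}u_vu_v^T\Big)^{-1}.$$

\emph{The second moment under $\sfP$.} Let $U$ have columns $u_v$, $v\in F_{j+2}$, and put $B=U^T(\mathrm{Id}+\frac1{100}UU^T)^{-1}U$. The singular values $s_i$ of $U$ satisfy $\sum(s_i-1)^2\le\eta^2N$, because $F_{j+2}$ is nearly orthonormal. The eigenvalues of $B$ are $g(s_i)$, where $g(x)=x^2/(1+x^2/100)$ is $10$-Lipschitz. Hence $\|B-g(1)\mathrm{Id}\|_2^2\le100\eta^2N$. Given the set $F_{j+2}$, the pair $(X,Y)$ is uniform among its ordered pairs of distinct elements, so $\E B_{XY}^2\le100\eta^2N/j^2$.

Let $B'$ be the $2\times2$ block of $B$ indexed by $X,Y$. It is positive semidefinite with trace at most $2$. By the Woodbury identity, the Gram matrix of $u_X,u_Y$ with respect to $A$ is $B'(\mathrm{Id}-B'/100)^{-1}$. Its off-diagonal entry is $T=B_{XY}/\det(\mathrm{Id}-B'/100)$, and the denominator is at least $0.98$. Since $j\ge sN$ and $\eta\le s/2000$, we get
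\begin{equation}\label{P:eq}
\E_\sfP T^2\le\frac{105\,\eta^2N}{j^2}\le\frac{(0.01)^2}N.
\end{equation}

\emph{The second moment under $\sfQ$.} Put $W=\frac1k\sum_{v\in\tau\setminus F_j}A^{1/2}u_vu_v^TA^{1/2}$. Using Jensen's inequality and then separating the diagonal terms, we find
\begin{equation}\label{Q:eq}
\E_\sfQ T^2=\E\big\|\E[W\mid\calF_j]\big\|_2^2\le\E\|W\|_2^2\le\E\frac1k+\E_\sfP T^2\le\frac{(1.06)^2}N.
\end{equation}

\emph{The means.} We have $\E_\sfP[T\mid\tau,\calF_j]\ge|A^{1/2}b_j|^2-\frac1{k-1}$, while $\E_\sfQ[T\mid\calF_j]=|A^{1/2}\E[b_j\mid\calF_j]|^2$. Since $b_j+\zeta_j$ is determined by $\calF_j$ and \eqref{bias:eq} fails,
\begin{equation}\label{means:eq}
\E_\sfP T-\E_\sfQ T\ge\E|A^{1/2}\zeta_j|^2-\frac1{100j}-\frac2N.
\end{equation}
Write $\zeta_j=\sum_{v\in\tau}a_vu_v$, where $a_v=1/j$ on $F_j$ and $a_v=-1/k$ elsewhere. Given $\tau$, the $a_v$ are exchangeable, have sum zero, and satisfy $\sum a_v^2=1/j+1/k$. Their second moment matrix therefore has operator norm $(1/j+1/k)/(m-1)\le1.2/(jN)$.

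Choose the family $(e_v)$ as a function of $\tau$, and let $\zeta'=\sum a_ve_v$. Then $|\zeta'|^2\ge1/j$ and $\E|\zeta_j-\zeta'|^2\le1.2\,\eta^2/j$. Moreover $\mathrm{Id}-A\le\frac1{100}\sum_{v\in\tau}u_vu_v^T$, so
$$\E\langle\zeta',(\mathrm{Id}-A)\zeta'\rangle\le\frac1{100}\,\E\sum_{v\in\tau}\langle u_v,\zeta'\rangle^2\le\frac{0.012}j.$$
It follows that $\E|A^{1/2}\zeta_j|^2\ge(\sqrt{0.988}-1.1\eta)^2/j\ge0.98/j$, so the right-hand side of \eqref{means:eq} is at least $0.96/j$. Together with \eqref{hellinger:eq}, \eqref{P:eq} and \eqref{Q:eq}, this gives $I_j\ge(0.96/1.07)^2N/j^2\ge3N/(4j^2)$.
\end{proof}

We now sum over $j$. The telescoping of conditional mutual informations is familiar from the ``pinning lemma'' of \cite{Mon,RT}.

\begin{proof}[Proof of Proposition \ref{entropy:prop}]
Suppose that \eqref{bias:eq} fails for all $j\in[j_0,j_1]$. Set
$$i_j=H(\tau\mid\calF_j)-H(\tau\mid\calF_{j+1})=H(X_{j+1}\mid\calF_j)-\E\log(m-j)\ge0.$$
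By exchangeability $I_j=H(X_{j+1}\mid\calF_j)-H(X_{j+2}\mid\calF_{j+1})$, so $i_j-i_{j+1}\ge I_j-2/N$. For $j\in[j_0,j_1]$, Lemma \ref{pair:lemma} then gives
$$i_j\ge\frac{3N}4\Big(\frac1j-\frac1{j_1+1}\Big)-1\ge\frac{3N}{4j}-751.$$
Summing once more,
$$H(\tau\mid\calF_{j_0})\ge\sum_{j=j_0}^{j_1}i_j\ge\frac{3N}4\log\frac{j_1+1}{j_0}-0.751N\ge\frac{3N}4\log\frac N{j_0}-6N.$$
This contradicts the hypothesis, because $\log(N/j_0)>64$.
\end{proof}

\subsection{Shrinking a complex}
Let $K$ be a finite simplicial complex of pure dimension $n$ with vertex set $\calV$. Let $\Phi_0\colon|K|\to\R^n$ be the map that is affine on simplices and sends $v$ to $u_v$. Denote by $\calR$ the set of nearly orthonormal $n$-simplices of $K$. Denote by $\calR'\supset\calR$ the set of $n$-simplices sharing at least $N/3$ vertices with some member of $\calR$.

\begin{prop}\label{shrink:prop}
There are an absolute constant $\kappa_1>0$ and a continuous map $\Phi\colon|K|\to\R^n$ such that:
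\begin{enumerate}
\item $|\Phi-\Phi_0|\le n^{-1/2}$ everywhere;
\item $\Phi=\Phi_0$ on every $n$-simplex that is not in $\calR'$;
\item the union of the images under $\Phi$ of the simplices in $\calR'$ has volume at most $e^{-\kappa_1n}|\calR'|/n!$.
\end{enumerate}
\end{prop}

The proof is completed in Subsection \ref{field:sub}. We first set aside the region where too many simplices overlap. For a nonempty $G\subset\calV$, let $\deg G$ be the number of members of $\calR$ containing $G$, and let $\conv G$ be the convex hull of the $u_v$, $v\in G$. Put $r_G=(\deg G)^{1/n}/(1000\sqrt n)$. Let $\Omega$ be the union of the $r_G$-neighbourhoods of the sets $\conv G$, over all $G$ with $r_G\ge n^{-1/2}$. Then
\begin{equation}\label{degree:eq}
(\deg G)^{1/n}\le1000\big(1+\sqrt n\,\dist(x,\conv G)\big)\qquad\text{for all $G$ and all $x\notin\Omega$.}
\end{equation}

\begin{lemma}\label{crowded:lemma}
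The $n^{-1/2}$-neighbourhood of $\Omega$ has volume at most $2^{-n}|\calR|/n!$.
\end{lemma}
\begin{proof}
By Lemma \ref{maurey:lemma}, the part coming from $G$ is covered by $4^N$ balls of radius $3r_G$. A Euclidean ball of radius $\rho$ has volume at most $(5\rho/\sqrt n)^n$, and $\sum_G\deg G\le2^N|\calR|$. The total volume is thus at most $8^N(0.015/n)^n|\calR|\le2^{-n}|\calR|/n!$.
\end{proof}

\subsection{Random faces}
Fix $L\ge4$ with $2e^{-L}<(\vare/8)^2$. Let $\alpha\colon\R\to[0,1]$ be the $C^1$ function equal to $0$ for $y\le0$, to $\sin^2(10\pi y)$ on $[0,\frac1{20}]$, and to $1$ for $y\ge\frac1{20}$. Let $\beta(y)=\alpha(y-L)$.

Given an $n$-simplex $\Delta$ of $K$ and $y\in[0,\infty)^\Delta$, we treat the vertices $v\in\Delta$ independently. We put $v$ in $Z$ with probability $\beta(y_v)$, in $\tau$ with probability $\alpha(y_v)-\beta(y_v)$, and in neither set otherwise. Each $v\in\tau$ then receives a fair sign $\chi_v=\pm1$, and $\chi_v=0$ for $v\notin\tau$. Set
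$$F=\{v:\chi_v=1\},\qquad S=\sum_v\chi_vu_v.$$
Expectation in this model is denoted by $\E_y$. We call $(\Delta,y)$ \emph{tame} if $\Delta\in\calR$ and:
\begin{itemize}
\item[(a)] at least $0.9N$ of the $y_v$ lie in $[\frac1{20},L]$, and $\sum_v\min(y_v,L+1)^2\le3N$;
\item[(b)] $\sum y_v\ge N$, and the point $x=\sum y_vu_v/\sum y_v$ is not in $\Omega$.
\end{itemize}
For a tame pair, $\tau$ is nearly orthonormal and $|\tau|\ge0.9N$, so the notation of Subsection \ref{entropy:sub} applies.

\begin{lemma}\label{sampling:lemma}
If $(\Delta,y)$ is tame then $\E_y\log\deg(Z\cup F_{j_0})\le N\log\big(10^4\sqrt{N/j_0}\big)$.
\end{lemma}
\begin{proof}
Write $j=j_0$. Let $y'_v=y_v/\alpha(y_v)$ on $Z\cup\tau$ and $y'_v=0$ elsewhere. Let $y''_v$ equal $y'_v$ on $Z$, $\frac mjy'_v$ on $F_j$, and $0$ elsewhere. Since $\alpha(y)\ge\min(20y,1)^2$ for $y\ge0$, the $y'_v$ are independent with mean $y_v$ and variance at most $1$. By (a),
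$$\E_y\sum_{v\in\tau}(y'_v)^2\le\sum_{0<y_v\le L+1}\frac{y_v^2}{\alpha(y_v)}\le4N.$$
Moreover $\E_y[y''\mid Z,\tau]=y'$, and sampling without replacement has no more variance than sampling with replacement. So any fixed vectors $z_v$ of norm at most $1$ satisfy
$$\E_y\Big|\sum(y''_v-y_v)z_v\Big|^2\le N+\frac Nj\cdot4N\le\frac{5N^2}j.$$
Let $\delta=\dist(x,\conv(Z\cup F_j))\le2$. We have $\delta\sum y''_v\le|\sum y''_v(u_v-x)|$ and $\sum y_v(u_v-x)=0$. Hence
$$N\delta\le\delta\sum y_v\le\Big|\sum(y''_v-y_v)(u_v-x)\Big|+2\Big|\sum(y''_v-y_v)\Big|,$$
and $\E_y\delta\le4\sqrt{5/j}\le9/\sqrt j$. We conclude by \eqref{degree:eq} and the concavity of the logarithm.
\end{proof}

Let $\Psi$ be the set of functions $\psi(Z,F)$, from pairs of subsets of $\calV$ to the closed unit ball of $\R^n$, that vanish unless $|F|\ge N/3$ and $F$ lies in a member of $\calR$.

\begin{lemma}\label{minimax:lemma}
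There is $\psi\in\Psi$ such that $\E_y\langle\psi(Z,F),S\rangle\ge\vare\sqrt N$ for all tame $(\Delta,y)$.
\end{lemma}
\begin{proof}
We may assume that tame pairs exist. Consider the closed convex hull of the laws of $(Z,\tau)$ that they define. For $\mu$ in this hull, $\E_\mu\langle\psi(Z,F),S\rangle$ is bilinear in $(\mu,\psi)$. Its maximum over $\Psi$ is $\E_\mu|\widehat S|$, where
$$\widehat S=1_{\{|F|\ge N/3\}}\,\E_\mu[S\mid Z,F].$$
By the minimax theorem, it suffices to prove $\E_\mu|\widehat S|\ge\vare\sqrt N$ for each such $\mu$, which we now fix.

The bound of Lemma \ref{sampling:lemma} is linear in the law, so it holds for $\mu$. Given $\calF_{j_0}$, there are at most $2^N\deg(Z\cup F_{j_0})$ possibilities for $\tau$. Since $\log(2\cdot10^4)<10$, Proposition \ref{entropy:prop} applies. It gives $j\in[j_0,j_1]$ such that $g=\E[\zeta_j\mid\calF_j]$ satisfies $j\,\E|g|^2\ge1/100$.

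Realize $F$ as $F_\nu$, where, given $(Z,\tau)$, the integer $\nu$ is binomial with parameters $(m,\frac12)$ and independent of the ordering. The event $\nu\ge N/3$ fails with exponentially small probability. On this event $g$ and $S$ are conditionally independent given $(Z,F)$, and
$$\E[S\mid\tau,\calF_j,\nu]=j\zeta_j+(2\nu-m)b_j.$$
As $2\nu-m$ has conditional mean zero, we get $\E\langle g,\widehat S\rangle=j\,\E|g|^2+o(1)\ge\frac j2\E|g|^2$. By Cauchy--Schwarz, $\E|\widehat S|^2\ge j/400\ge sN/400$. Finally $\E|\widehat S|^4\le\E|S|^4\le3N^2$, so H\"older's inequality gives
$$\E|\widehat S|\ge\frac{(\E|\widehat S|^2)^{3/2}}{(\E|\widehat S|^4)^{1/2}}\ge\frac{s^{3/2}\sqrt N}{8000\sqrt3}\ge\vare\sqrt N.\qedhere$$
\end{proof}

\subsection{A contracting vector field}\label{field:sub}
Fix $\psi$ as in Lemma \ref{minimax:lemma}. For every $n$-simplex $\Delta$ of $K$ and $y\in[0,\infty)^\Delta$ define
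$$\xi(y)=\E_y\,\psi(Z,F).$$
A vertex with $y_v=0$ never belongs to $Z\cup F$, so these functions agree on common faces. They are $C^1$, have norm at most $1$, and vanish when $\Delta\notin\calR'$.

Give $v$ the \emph{label} $\ell_v=1$ if $v\in F$, $\ell_v=2$ if $v\in Z$, and $\ell_v=0$ otherwise. As functions of $y_v$, the probabilities of these labels are $\phi_1=(\alpha-\beta)/2$, $\phi_2=\beta$ and $\phi_0=1-\phi_1-\phi_2$. Put $h_v=\phi'_{\ell_v}(y_v)/\phi_{\ell_v}(y_v)$. Since $\phi'_i$ vanishes wherever $\phi_i$ does,
$$\partial_v\xi(y)=\E_y[h_v\,\psi(Z,F)].$$
The $h_v$ are independent and centred, and the identity $(\alpha')^2=400\pi^2\alpha(1-\alpha)$ gives $\E_yh_v^2\le400\pi^2<63^2$. Bessel's inequality, used as in the Cram\'er--Rao bound, yields
\begin{equation}\label{bessel:eq}
\sum_{v\in\Delta}|\partial_v\xi(y)|^2\le64^2.
\end{equation}

\begin{lemma}\label{divergence:lemma}
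There is an absolute constant $\kappa_2>0$ with the following property. For each $\Delta\in\calR$ there is a Borel set $Y_\Delta\subset[0,\infty)^\Delta$, of measure at most $e^{-\kappa_2N}$ with respect to $e^{-\sum y_v}dy$, such that every $y\notin Y_\Delta$ satisfying \emph{(b)} also satisfies
$$\sum_{v\in\Delta}\langle u_v,\partial_v\xi(y)\rangle\ge\frac\vare2\sqrt N.$$
\end{lemma}
\begin{proof}
Let the $y_v$ be independent exponential variables of mean $1$. By Hoeffding's inequality, (a) fails with exponentially small probability. Put $d_v=h_v-\chi_v$, so that
$$\sum_v\langle u_v,\partial_v\xi\rangle=\E_y\langle\psi,S\rangle+\E_y\Big\langle\psi,\sum_vd_vu_v\Big\rangle.$$
If (a) and (b) hold, the first term is at least $\vare\sqrt N$. Let $(e_v)$ be the orthonormal basis associated with $\Delta$. Given $y$, the $d_v$ are independent and centred, with $\E_yd_v^2\le64^2$. Hence replacing $u_v$ by $e_v$ changes the second term by at most $64\eta\sqrt N=\vare\sqrt N/4$. The numbers $g_v=\langle\psi(Z,F),e_v\rangle$ depend only on the labels, and $\sum g_v^2\le1$. It remains to show that
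\begin{equation}\label{error:eq}
\E_y\Big|\sum_vg_vd_v\Big|\le\frac\vare4\sqrt N
\end{equation}
outside an exponentially small set of values of $y$.

We work with the joint law of the independent triples $(y_v,\ell_v,\chi_v)$. Let $q_i$ be the probability of the label $i$. Integration by parts gives
$$\E[h_v1_{\{\ell_v=i\}}]=\int_0^\infty\phi_i'(y)e^{-y}\,dy=q_i-\phi_i(0).$$
On the other hand, $\E[\chi_v1_{\{\ell_v=i\}}]$ equals $-q_1,q_1,0$ for $i=0,1,2$. Therefore $\E[d_v\mid\ell_v]$ takes the values $-q_2/q_0,0,1$ respectively. Its second moment is $q_2^2/q_0+q_2\le2e^{-L}<(\vare/8)^2$.

Truncate $d_v$ at a large absolute constant and subtract the conditional mean of the result given $\ell_v$. This gives a decomposition $d_v=d_v'+d_v''$, where $d'_v$ is bounded by an absolute constant, $\E[d'_v\mid\ell_v]=0$, and $\E(d''_v)^2<(\vare/8)^2$.

Given all the labels, the $g_v$ are fixed and the $d'_v$ are independent and centred. By Hoeffding's inequality, $|\sum g_vd'_v|>\vare\sqrt N/16$ with exponentially small probability. This sum is always $O(\sqrt N)$, so Markov's inequality gives $\E_y|\sum g_vd'_v|\le\vare\sqrt N/8$ outside an exponentially small set of $y$.

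Finally, $\E_y|\sum g_vd''_v|\le(\sum_v\E_y(d''_v)^2)^{1/2}$. The terms of the last sum are independent bounded functions of the $y_v$, with common mean less than $(\vare/8)^2$. One more application of Hoeffding's inequality proves \eqref{error:eq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shrink:prop}]
Let $p=(p_v)$ denote barycentric coordinates, and give each $n$-simplex the Lebesgue measure $dp$ of total mass $1/n!$. A vector of independent exponential variables has the form $\rho p$, where $p$ is uniform, $\rho$ is independent of $p$, and $\rho\in[N,2N]$ with probability at least $1/3$. So we can fix $\rho\in[N,2N]$ such that the sets $\{p:\rho p\in Y_\Delta\}$, for $\Delta\in\calR$, have total measure at most $3e^{-\kappa_2N}|\calR|/n!$.

Define $t>0$ by $64t=\min\{\vare/128,\ \eta^2/4,\ \kappa_2/2\}$, and set
$$\Phi(p)=\Phi_0(p)-\frac{t\sqrt N}\rho\,\xi(\rho p).$$
Properties (1) and (2) are clear. On a simplex $\Delta$, the Jacobian of $\Phi$ is $J(A)$, where $A$ has columns $u_v-t\sqrt N\,\partial_v\xi(\rho p)$. If $U$ has columns $u_v$, then $\|U\|_1\le N$, and $\|A-U\|_1\le64tN$ by \eqref{bessel:eq}. We divide the points $p$ of the simplices $\Delta\in\calR'$ into four classes.
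\begin{itemize}
\item If $\Phi_0(p)\in\Omega$, then $\Phi(p)$ lies in the set estimated in Lemma \ref{crowded:lemma}.
\item If $\Delta\notin\calR$, then $\|A\|_1\le(1-\eta^2/4)N$ by \eqref{irregular:eq}.
\item If $\Delta\in\calR$ and $\rho p\in Y_\Delta$, then $\|A\|_1\le(1+\kappa_2/2)N$. These points have total measure at most $3e^{-\kappa_2N}|\calR|/n!$.
\item At all other points, Lemma \ref{divergence:lemma} and \eqref{bessel:eq} give
$$\|A\|_2^2\le(1-t\vare+64^2t^2)N\le(1-t\vare/2)N.$$
\end{itemize}
By \eqref{det:eq} and the area formula, the image of each class has volume at most $|\calR'|/n!$ times an exponentially small factor. This proves (3).
\end{proof}

\subsection{Hyperbolic simplices}
For a simplex $\Delta$ in $\matH^n$ and $a\in\matH^n$, let $J_\Delta(a)$ be the value of $J$ on the vectors $u^a(v)$, $v\in\Delta$. In the hyperboloid model, $J_\Delta(a)=|\det(v)_{v\in\Delta}|/\prod_v\cosh d(a,v)$. Hence
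\begin{equation}\label{lipschitz:eq}
J_\Delta(x)\le e^{Nd(a,x)}J_\Delta(a).
\end{equation}
The proof of the next lemma uses the barycentre method of Besson, Courtois and Gallot \cite{BCG}.

\begin{lemma}\label{thin:lemma}
For every $\theta>0$, the set $\{x\in[\Delta]:J_\Delta(x)\le\theta\}$ has volume at most $(40\theta+2^{-n})/n!$.
\end{lemma}
\begin{proof}
We may assume that $[\Delta]$ is nondegenerate. For $x$ in its interior, write $u_v=u^x(v)$. Let $p=p(x)$ be the probability vector with $\sum p_vu_v=0$, and put $\Sigma=\sum p_vu_vu_v^T$. The function $\log\cosh d(\cdot,v)$ has gradient $-u_v$ and Hessian $\mathrm{Id}-u_vu_v^T>0$. So $x$ is the unique minimum of $\sum p_v\log\cosh d(\cdot,v)$, and the map $x\mapsto p$ is injective. Differentiating $\sum p_vu_v=0$, and taking the determinant of $\sum p_v(u_v,1)(u_v,1)^T$, we obtain
$$dx=\frac{J_\Delta(x)}{\det(\mathrm{Id}-\Sigma)}\,dp,\qquad J_\Delta(x)^2\prod_vp_v=\det\Sigma.$$
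Let $\mu$ be the largest eigenvalue of $\Sigma$. The others lie in $[0,\frac12]$ and have sum at most $1-\mu$. Therefore
$$\det(\mathrm{Id}-\Sigma)\ge\frac{1-\mu}4,\qquad\det\Sigma\le\Big(\frac{1-\mu}{n-1}\Big)^{n-1}.$$
The points with $\mu\le0.9$ and $J_\Delta\le\theta$ thus have volume at most $40\theta/n!$. Since $\int\prod p_v^{-1/2}dp=\pi^{N/2}/\Gamma(N/2)$, the points with $\mu>0.9$ have volume at most
$$\frac{4\cdot10^{-(n-3)/2}}{(n-1)^{(n-1)/2}}\cdot\frac{\pi^{N/2}}{\Gamma(N/2)}=\Big(\frac{2\pi}{10e}\Big)^{n/2}\frac{e^{o(n)}}{n!}\le\frac{2^{-n}}{n!}.\qedhere$$
\end{proof}

Set $r=n^{-1/4}$, and let $B_a$ be the closed ball of radius $r$ about $a\in\matH^n$. Let $w_n$ be the volume of a Euclidean ball of radius $\tanh r-2n^{-1/2}$. Then
\begin{equation}\label{balls:eq}
V(r)\le V(r+n^{-1/3})\le e^{o(n)}w_n.
\end{equation}
We say that $\Delta$ is \emph{active} at $a$ if $[\Delta]$ meets $B_a$, and $\Delta$ has a triangular face whose three edges all pass within distance $2$ of $a$.

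\begin{lemma}\label{active:lemma}
The set $A_\Delta$ of points at which $\Delta$ is active has volume at most $e^{o(n)}w_n$.
\end{lemma}
\begin{proof}
Fix one of the at most $N^3$ triangular faces. Since triangles are uniformly thin, the set of points within distance $2$ of all three of its edges has diameter at most an absolute constant $\rho_0$. If this set is nonempty, pick a point $o$ in it. The Klein chart at $o$ is bi-Lipschitz on the ball $B(o,\rho_0+2)$, with an absolute constant. By Lemma \ref{maurey:lemma} with $k=O(n^{2/3})$, the set $[\Delta]\cap B(o,\rho_0+1)$ is covered by $N^k=e^{o(n)}$ hyperbolic balls of radius $n^{-1/3}$. Hence $A_\Delta$ is covered by $e^{o(n)}$ balls of radius $r+n^{-1/3}$, and \eqref{balls:eq} applies.
\end{proof}

\subsection{Proof of Theorem \ref{weights:teo}}
Let $T_\Delta=\{x\in[\Delta]:J_\Delta(x)\le e^{-\eta^2n/4}\}$, and define
$$\omega_\Delta(a)=\frac1{w_n}\left(\frac{e^{-\kappa_1n}}{n!}\,1_{A_\Delta}(a)+\vol(B_a\cap T_\Delta)\right).$$
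The integral of $\vol(B_a\cap T_\Delta)$ over $a$ is $V(r)\vol(T_\Delta)$. So Lemmas \ref{thin:lemma} and \ref{active:lemma} give $\int\omega_\Delta\le e^{-\kappa n}/n!$, with $\kappa=\frac12\min\{\kappa_1,\eta^2/4\}$.

Now let $\calZ$ support a cycle $z$ of nonzero degree, and fix $a\in\matH^n$. Let $K$ be the finite abstract complex generated by the simplices of $\calZ$ whose hulls meet $B_a$. Apply Proposition \ref{shrink:prop} to $K$ with $u_v=u^a(v)$.

Let $z_a$ be the part of $z$ carried by $K$. Every face appearing in $\partial z_a$ also belongs to a simplex whose hull misses $B_a$. Thus $\Phi_0$ maps $\partial z_a$ outside the ball $u^a(B_a)$, which has radius $\tanh r$, and $\Phi_0(z_a)$ has nonzero degree over this ball. The linear homotopy from $\Phi_0$ to $\Phi$ keeps $\partial z_a$ off the concentric ball of radius $\tanh r-2n^{-1/2}$. The image of $\Phi$ therefore contains this smaller ball, and
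$$w_n\le\frac{e^{-\kappa_1n}}{n!}|\calR'|+\sum_{\Delta\notin\calR'}\vol(B_a\cap[\Delta]),$$
where the sum runs over $n$-simplices of $K$.

A simplex in $\calR'$ has three vertices whose vectors $u_v$ lie within $0.1$ of three orthonormal vectors. The midpoints of the corresponding edges have norm less than $0.81<\tanh2$, so the simplex is active at $a$. If instead $\Delta\notin\calR'$, then $J_\Delta(a)\le e^{-\eta^2n/2+o(n)}$ by \eqref{det:eq} and \eqref{irregular:eq}, so $B_a\cap[\Delta]\subset T_\Delta$ by \eqref{lipschitz:eq}. We conclude that $\sum_{\Delta\in\calZ}\omega_\Delta(a)\ge1$.\qed

\section{Three-manifolds}\label{three:sec}
Let $c(M)$ be the Matveev complexity of a compact $3$-manifold, that is, the least number of vertices of a simple spine. Let $c_\infty(M)$ be its stable version. We need the following results, which we state for orientable manifolds.

\begin{teo}[\cite{FFM}]\label{FFM:teo}
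\leavevmode
\begin{enumerate}
\item For every $\epsilon>0$ there is a closed hyperbolic $3$-manifold $P$ with $\sigma(P)\le(1+\epsilon)\|P\|$.
\item The invariant $c_\infty$ is additive over the pieces of the JSJ decomposition. It vanishes on Seifert manifolds, and it is at least the simplicial volume on hyperbolic manifolds of finite volume.
\item We have $c_\infty=\sigma_\infty$ on closed irreducible $3$-manifolds with infinite fundamental group.
\end{enumerate}
\end{teo}

This section is devoted to the next theorem.

\begin{teo}\label{hyperbolic:teo}
Every orientable complete hyperbolic $3$-manifold $M$ of finite volume satisfies $c_\infty(M)=\|M\|$.
\end{teo}

Theorem \ref{three:teo} follows from it. Indeed, we may pass to the orientation covering, which is irreducible and has infinite fundamental group. By geometrization its JSJ pieces are Seifert or hyperbolic, and its simplicial volume is the sum of those of the hyperbolic pieces \cite{Soma}. It remains to apply (2) and (3).

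The idea for Theorem \ref{hyperbolic:teo} is to find a covering of $M$ that looks like a covering of $P$ on most of its volume. We then pull back the triangulation of $P$ where this makes sense, and fill in the rest cheaply.

\subsection{Approximate coverings}
Let $M=\Gamma\backslash\matH^3$ be as in Theorem \ref{hyperbolic:teo}. The group $\Gamma$ has property $\mathrm{EMD}^*$. This comes from work of Kechris \cite{Kec} and Bowen and Tucker-Drob \cite{BT}, together with the virtual fibring theorems of Agol and Wise; see \cite{FLPS} for closed $M$ and \cite{FLMQ} in general.

The property means the following. Let $\Gamma$ act ergodically on a standard probability space $(X,\mu)$, preserving the measure. Take Borel sets $A_1,\dots,A_k\subset X$ and a finite set $E\subset\Gamma$. Then the profinite completion $\widehat\Gamma$, with its Haar measure $\nu$, contains Borel sets $B_1,\dots,B_k$ for which all the differences $\nu(B_i\cap eB_j)-\mu(A_i\cap eA_j)$, with $e\in E$, are as small as we wish.

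\begin{lemma}\label{approx:lemma}
Let $P$ be a closed orientable hyperbolic $3$-manifold and let $R,\delta>0$. There are a finite covering $M'\to M$, a relatively compact Borel set $U\subset M'$, and local isometries $f_x\colon B(x,R)\to P$ for $x\in U$, such that:
\begin{enumerate}
\item $\vol(M'\setminus U)\le\delta\vol(M')$, and the injectivity radius exceeds $R$ on $U$;
\item $d(f_x(z),f_y(z))<\delta$ whenever both maps are defined at $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a bounded Borel set $U_0\subset\matH^3$ that projects injectively to $M$ and has volume at least $(1-\delta/2)\vol(M)$. Let $E=\{e\in\Gamma:d(U_0,eU_0)\le2R\}$. Let $X\cong\pi_1(P)\backslash\mathrm{Isom}^+(\matH^3)$ be the compact space of orientation-preserving local isometries $\matH^3\to P$. The action $\gamma f=f\circ\gamma^{-1}$ of $\Gamma$ on $X$ preserves the Haar probability measure, and it is ergodic by Moore's theorem.

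Partition $X$ into finitely many Borel sets $A_i$ of small diameter, and take sets $B_i\subset\widehat\Gamma$ as above. Since $1\in E$, they nearly form a partition. After a change of small measure, they form a partition pulled back from a finite quotient $\Gamma/\Gamma'$. Define $\varphi\colon\Gamma/\Gamma'\to X$ by sending $B_i$ to a point of $A_i$. If $A_i\cap eA_j$ is empty, then $B_i\cap eB_j$ has small measure. Hence, for all $q\in\Gamma/\Gamma'$ outside an exceptional set of proportion at most $\delta/2$, the points $e\varphi(e^{-1}q)$ with $e\in E$ are as close to $\varphi(q)$ as we wish. By residual finiteness we may shrink $\Gamma'$, keeping it normal, so that $M'=\Gamma'\backslash\matH^3$ has injectivity radius greater than $R$ on the image of $\Gamma U_0$.

For $\gamma\in\Gamma$ put $f_\gamma=\varphi(\gamma^{-1}\Gamma')\circ\gamma^{-1}$. Then $f_{\gamma'\gamma}=f_\gamma\circ(\gamma')^{-1}$ for $\gamma'\in\Gamma'$. Call $\gamma$ \emph{good} if $q=\gamma^{-1}\Gamma'$ is not exceptional. In that case $f_{\gamma e}=(e\varphi(e^{-1}q))\circ\gamma^{-1}$ is within $\delta$ of $f_\gamma$ on the $R$-neighbourhood of $\gamma U_0$, for all $e\in E$.

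Let $U\subset M'$ be the image of the union of the sets $\gamma U_0$ with $\gamma$ good. For $x$ in the image of $\gamma U_0$, let $f_x$ be induced by $f_\gamma$. If $z\in B(x,R)\cap B(y,R)$, the lifts of $x$ and $y$ near a lift of $z$ lie in sets $\gamma U_0$ and $\gamma eU_0$ with $e\in E$. This gives (2).
\end{proof}

\subsection{Delaunay triangulations}
Fix $\epsilon>0$. By Theorem \ref{FFM:teo} there is a closed orientable hyperbolic manifold $P$ with a triangulation $\calT$ such that
\begin{equation}\label{model:eq}
|\calT|\le(1+\epsilon)\vol(P)/v_3.
\end{equation}
Passing to a covering, we may assume that $P$ has injectivity radius greater than $100$. Choose a finite set $S\subset P$ in general position, with mutual distances greater than $1$, such that every point of $P$ is at distance less than $2$ from $S$. Let $\calD$ be its Delaunay triangulation. By general position and compactness, the lifted triangulation of $\matH^3$ keeps its combinatorics when its vertices are moved independently by a small enough amount.

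By uniqueness of PL structures in dimension three, we may assume that $\calT$ and $\calD$ have a common subdivision $\calD^*$. Let $\rho$ bound the diameters of the lifts to $\matH^3$ of the tetrahedra of $\calT$. From now on $C$ denotes constants that depend only on these data.

Apply Lemma \ref{approx:lemma} with $R=\rho+200$ and a small $\delta$. If $M'$ has cusps, choose horocusps at distance more than $2R$ from $U$, whose lifts to $\matH^3$ are at mutual distances greater than $100$. All this can be pulled back to a further finite covering. So we may assume that the injectivity radius exceeds $100$ outside the horocusps.

We build a finite set $S'\subset M'$ in three steps.
\begin{itemize}
\item Take a maximal $\frac12$-separated subset of $\bigcup_{x\in U}f_x^{-1}(S)$.
\item Add points outside the horocusps, one at a time and each at distance at least $3$ from the previous ones, for as long as possible.
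\item Move the points by less than $\delta$ into general position.
\end{itemize}
The set $S'$ is $\frac13$-separated, and it is $4$-dense outside the horocusps. Let $x\in U$. By Lemma \ref{approx:lemma}(2), inside $B(x,R-1)$ the union in the first step consists of clusters of radius $\delta$ about the points of $f_x^{-1}(S)$. In $B(x,R-5)$, the first step selects one point from each cluster and the second adds nothing. So on $B(x,R-10)$ the set $S'$ is a $2\delta$-perturbation of $f_x^{-1}(S)$.

Consider the Voronoi decomposition of $\matH^3$ defined by the functions $\cosh d(\cdot,v)$, for the lifts $v$ of the points of $S'$, together with the exponentials of the signed distances from the lifted horocusps. All these functions are linear in the hyperboloid model. Each face of positive codimension lies outside the open horoballs, hence within distance $4$ of the sites that define it. At most one of these sites is a horoball, and the others project to distinct points of $S'$. By general position, the dual decomposition, given by the convex hull construction \cite{EP}, is a geodesic triangulation $\calD'$ of $M'$ with ideal vertices at the cusps. Each tetrahedron has at most one ideal vertex, and each point of $S'$ belongs to a universally bounded number of tetrahedra.

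Call a tetrahedron of $\calD'$ \emph{bad} if none of its finite vertices is within distance $1$ of $U$. The balls of radius $\frac16$ about the finite vertices of bad tetrahedra are disjoint and miss $U$. Hence
\begin{equation}\label{bad:eq}
\#\{\text{bad tetrahedra}\}\le C\delta\vol(M').
\end{equation}

Let $W$ be the union of the tetrahedra of $\calD'$ that meet $B(x,\rho+50)$ for some $x\in U$. The Delaunay condition is local. So, for small $\delta$, the triangulation $\calD'$ on $B(x,R-30)$ is a small perturbation of the pull-back of $\calD$ by $f_x$. Send each vertex $v$ of $W$ to the point of $S$ nearest to $f_x(v)$; by Lemma \ref{approx:lemma}(2) this does not depend on $x$. We obtain a simplicial map $f\colon W\to P$, which is locally injective and is a local homeomorphism on the interior of $W$.

\begin{lemma}\label{sheets:lemma}
If $\delta$ is small, the number of tetrahedra of $W$ lying over any given tetrahedron of $\calD$ is at most
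$$k=(1+\epsilon)\frac{\vol(M')}{\vol(P)}+C\delta\vol(M').$$
\end{lemma}
\begin{proof}
A tetrahedron that is not bad has all its neighbours in $W$. So the numbers of preimages of two adjacent tetrahedra of $\calD$ differ by at most the number of bad tetrahedra. By \eqref{bad:eq} and the connectedness of $P$, any two of these numbers differ by at most $C\delta\vol(M')$. For small $\delta$, the map $f$ increases the volume of each tetrahedron by a factor at most $1+\epsilon$. The smallest of the numbers is therefore at most $(1+\epsilon)\vol(M')/\vol(P)$.
\end{proof}

\subsection{Proof of Theorem \ref{hyperbolic:teo}}
A \emph{large tetrahedron} is a lift along $f$, with image in the interior of $W$, of the characteristic map of a tetrahedron of $\calT$. A lift is determined by the image of one point, so there are at most $k|\calT|$ large tetrahedra. Uniqueness of lifts also shows that two of their open faces are either equal or disjoint. Hence they triangulate their union $W_0$, and the frontier $\partial W_0$ is a union of faces.

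For $x\in U$, the restriction of $f$ to $B(x,\rho+50)$ lifts to an embedding into $\matH^3$ that is within distance $5$ of an isometry. By the choice of $\rho$, it follows that $B(x,20)\subset W_0$. In particular, every tetrahedron of $\calD'$ that is not bad lies in the interior of $W_0$.

Pull $\calD^*$ back to $W$, and extend it to a subdivision of $\calD'$ by coning the remaining simplices in order of increasing dimension. In this fine triangulation, each tetrahedron of $\calD'$ is cut into at most $C$ pieces and $W_0$ is a subcomplex. By \eqref{bad:eq}, at most $C\delta\vol(M')$ fine tetrahedra lie outside $W_0$.

Keep the fine triangulation outside $W_0$ and on $\partial W_0$, and use the large tetrahedra inside $W_0$. To make the two match, consider in order of increasing dimension the large simplices that are not contained in $\partial W_0$. Whenever the boundary of one of them has been subdivided, cone it from an interior point. This affects only the large tetrahedra that meet $\partial W_0$, and cuts each of them into at most $C$ pieces. Each of these meets a bad tetrahedron, and a tetrahedron of $\calD'$ meets at most $C$ large ones. So at most $C\delta\vol(M')$ large tetrahedra are affected.

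By \eqref{model:eq}, the resulting triangulation of $M'$ has at most
$$k|\calT|+C\delta\vol(M')\le\Big(\frac{(1+\epsilon)^2}{v_3}+C\delta\Big)\vol(M')$$
tetrahedra. Its dual $2$-skeleton is a simple spine with one vertex for each tetrahedron. We divide by the degree of the covering, let $\delta\to0$, and then let $\epsilon\to0$. This gives $c_\infty(M)\le\vol(M)/v_3=\|M\|$. The opposite inequality is part of Theorem \ref{FFM:teo}.\qed

\section{Concluding remarks}\label{final:sec}

\subsection{Integral foliated simplicial volume}
Let $M$ be closed and oriented, with $\Gamma=\pi_1(M)$. The \emph{stable integral simplicial volume} $\|M\|^\Z_\infty$ is defined like $\sigma_\infty(M)$, using the $\ell^1$-norm of integral fundamental cycles. The \emph{integral foliated simplicial volume} $\|M\|^{\Z,\calF}$ is the infimum of $\sum_i\int_X|f_i|$, taken over all probability measure preserving actions of $\Gamma$ on standard spaces $X$ and all fundamental cycles
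$$\sum_if_i\otimes\sigma_i\in L^\infty(X,\Z)\otimes_{\Z\Gamma}C_n(\widetilde M;\Z).$$
Here $\widetilde M$ is the universal covering. One has $\|M\|^{\Z,\calF}\le\|M\|^\Z_\infty$ \cite{LP}. The following strengthens \cite[Theorem 1.8]{FLPS}, which says that $\|M\|\le C_n\|M\|^{\Z,\calF}$ with $C_n<1$ for closed hyperbolic manifolds of dimension $n\ge4$.

\begin{teo}\label{foliated:teo}
There is an absolute constant $\kappa>0$ such that every closed oriented hyperbolic manifold $M$ of dimension $n\ge4$ satisfies
$$e^{\kappa n}\|M\|\le\|M\|^{\Z,\calF}\le\|M\|^\Z_\infty\le D_n\|M\|.$$
\end{teo}
\begin{proof}
The triangulations in the proof of Proposition \ref{converse:prop} are simplicial complexes. Ordering their vertices turns them into integral fundamental cycles, which gives the upper bound.

For the lower bound, the result just quoted allows us to assume that $n$ is large. Take a fundamental cycle as above. By \cite[Section 2]{FLPS}, the chain $\sum_{i,\gamma}f_i(\gamma^{-1}x)\,\gamma\sigma_i$ is a locally finite fundamental cycle of $\matH^n$ for almost every $x\in X$. Let $\Delta_i$ be the vertex set of $\sigma_i$, and omit the indices with $|\Delta_i|<N$. Theorem \ref{weights:teo} gives
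$$\sum_{i,\gamma}|f_i(\gamma^{-1}x)|\,\omega_{\gamma\Delta_i}(a)\ge1.$$
Integrating over $x\in X$ and over $a$ in a fundamental domain, we obtain $\vol(M)\le e^{-\kappa n}v_n\sum_i\int_X|f_i|$.
\end{proof}

For large $n$, Corollary \ref{cycles:cor} and the same triangulations give these two bounds for L\"oh's stable weightless simplicial volume with $\mathbb F_p$ coefficients \cite{Loh}, uniformly in $p$.

\subsection{The exponent}
Proposition \ref{entropy:prop} concerns only simplices that are very close to orthonormal frames, and this is why $\kappa$ is small. The exponent $\frac12$ in Proposition \ref{converse:prop} comes from the determinant of $n$ independent random unit vectors, which is about $e^{-n/2}$. We have not been able to decide whether triangulations can do exponentially better than random ones.

\begin{quest}\label{exponent:quest}
Is $\sigma_\infty(M)=e^{n/2+o(n)}\|M\|$, uniformly over closed hyperbolic $n$-manifolds $M$?
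\end{quest}

\begin{thebibliography}{99}

\bibitem{BCG} G.~Besson, G.~Courtois, S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BC} K.~Bou-Rabee, Y.~Cornulier, \emph{Systolic growth of linear groups}, Proc. Amer. Math. Soc. \textbf{144} (2016), 529--533.

\bibitem{BT} L.~Bowen, R.~D.~Tucker-Drob, \emph{On a co-induction question of Kechris}, Israel J. Math. \textbf{194} (2013), 209--224.

\bibitem{CT} T.~M.~Cover, J.~A.~Thomas, \emph{Elements of information theory}, second edition, Wiley, 2006.

\bibitem{DCELU} M.~D'Achille, N.~Curien, N.~Enriquez, R.~Lyons, M.~\"Unel, \emph{Ideal Poisson--Voronoi tessellations on hyperbolic spaces}, {\tt arXiv:2303.16831}.

\bibitem{DT} M.~D'Achille, C.~Th\"ale, \emph{Face volume densities of positive-intensity and ideal Poisson--Voronoi tessellations in hyperbolic spaces}, {\tt arXiv:2606.26049}.

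\bibitem{EP} D.~B.~A.~Epstein, R.~C.~Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. \textbf{27} (1988), 67--80.

\bibitem{FLMQ} D.~Fauser, C.~L\"oh, M.~Moraschini, J.~P.~Quintanilha, \emph{Stable integral simplicial volume of $3$-manifolds}, J. Topol. \textbf{14} (2021), 608--640.

\bibitem{FFM} S.~Francaviglia, R.~Frigerio, B.~Martelli, \emph{Stable complexity and simplicial volume of manifolds}, J. Topol. \textbf{5} (2012), 977--1010.

\bibitem{FLPS} R.~Frigerio, C.~L\"oh, C.~Pagliantini, R.~Sauer, \emph{Integral foliated simplicial volume of aspherical manifolds}, Israel J. Math. \textbf{216} (2016), 707--751.

\bibitem{Gro} M.~Gromov, \emph{Volume and bounded cohomology}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{56} (1982), 5--99.

\bibitem{HM} U.~Haagerup, H.~J.~Munkholm, \emph{Simplices of maximal volume in hyperbolic $n$-space}, Acta Math. \textbf{147} (1981), 1--11.

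\bibitem{Kec} A.~S.~Kechris, \emph{Weak containment in the space of actions of a free group}, Israel J. Math. \textbf{189} (2012), 461--507.

\bibitem{Loh} C.~L\"oh, \emph{Simplicial volume with $\mathbb F_p$-coefficients}, {\tt arXiv:1808.09497}.

\bibitem{LP} C.~L\"oh, C.~Pagliantini, \emph{Integral foliated simplicial volume of hyperbolic $3$-manifolds}, Groups Geom. Dyn. \textbf{10} (2016), 825--865.

\bibitem{MT} J.~Milnor, W.~Thurston, \emph{Characteristic numbers of $3$-manifolds}, Enseign. Math. \textbf{23} (1977), 249--254.

\bibitem{Mon} A.~Montanari, \emph{Estimating random variables from random sparse observations}, Eur. Trans. Telecommun. \textbf{19} (2008), 385--403.

\bibitem{Pis} G.~Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B.~Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp.~V, \'Ecole Polytechnique, Palaiseau, 1981.

\bibitem{RT} P.~Raghavendra, N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms (2012), 373--387.

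\bibitem{Soma} T.~Soma, \emph{The Gromov invariant of links}, Invent. Math. \textbf{64} (1981), 445--454.

\bibitem{Thu} W.~P.~Thurston, \emph{The geometry and topology of $3$-manifolds}, lecture notes, Princeton, 1979.

\end{thebibliography}
\end{document}
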